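\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\E}{\mathsf{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\Ba}{\mathbf{B}}
\newcommand{\V}{\mathbf{V}}
\newcommand{\cc}{\mathsf{c}}
\newcommand{\eps}{\varepsilon}
\newcommand{\wh}{\widehat}
\renewcommand{\ge}{\geqslant}
\renewcommand{\le}{\leqslant}

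\begin{document}

\title{The sharp threshold for strong regularization by fractional noise on the Besov scale}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the equation
$$dX_t=b(X_t)\,dt+dW^H_t$$
in $\R^d$, where $W^H$ is a fractional Brownian motion with any Hurst parameter $H\in(0,1)$ and the time-independent drift belongs to a Besov space $\B^\beta_p$ of positive or negative regularity. In the subcritical regime $\beta-\frac dp>1-\frac1H$, strong well-posedness turns out to be decided by the exponent
$$\beta_2=\beta-d\Bigl(\frac1p-\frac12\Bigr)_+.$$
If $\beta_2>1-\frac1{2H}$, the equation has a unique strong solution. If $\beta_2<1-\frac1{2H}$ and $d\ge2$, we construct a divergence-free drift for which, from every initial point, weak solutions exist and none of them is strong. Thus the Catellier--Gubinelli condition is needed only in the $L_2$ sense, and in this sense it is optimal. We also prove weak existence for $\beta_2>\frac12-\frac1{2H}$. In dimension one we obtain strong well-posedness for all $b\in\C^\beta$ with $\beta>\frac12-\frac1{2H}$, which extends the Bass--Chen threshold to every $H$.
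\end{abstract}

\section{Introduction}

Equations driven by fractional Brownian motion (fBM) are the main testing ground for regularization by noise outside the reach of It\^o calculus. The subject of this article is the equation
\begin{equation}\label{SDE}
dX_t=b(X_t)\,dt+dW^H_t,\quad t\in[0,1],\qquad X_0=x\in\R^d,
\end{equation}
in which $W^H$ is a $d$-dimensional fBM, $H\in(0,1)$, and $b$ lies in a Besov space $\B^\beta_p$. The drift may therefore be a Sobolev function, a measure or a distribution. For $d\ge2$ we find, up to the endpoint, all subcritical parameters for which \eqref{SDE} is strongly well-posed (Theorems~\ref{T:strong} and~\ref{T:no}). We also enlarge the range of weak existence (Theorem~\ref{T:weak}) and show that in dimension one strong well-posedness persists far below the multidimensional threshold.

For $H=\frac12$ the theory is classical. Strong well-posedness holds for bounded drifts by Zvonkin and Veretennikov \cite{Zv,Ver}, and for $b\in L_p$, $p>d$, $p\ge2$, by Krylov and R\"ockner \cite{KR}. Distributions of regularity above $-\frac12$ are allowed for weak solutions \cite{FIR,ZZ} and, if $d=1$, for strong solutions as well \cite{BC}.

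For $H\ne\frac12$ the subject starts with Nualart and Ouknine \cite{NO}, and it has since developed along two separate lines. The first measures the drift in the H\"older--Besov spaces $\C^\beta$. Catellier and Gubinelli \cite{CG} proved strong well-posedness for $\beta>1-\frac1{2H}$; see also \cite{Le,ART,GG}. Weak existence holds for $\beta>\frac12-\frac1{2H}$ \cite{GG}, and so does weak uniqueness if $H\le\frac12$ \cite{BM}. The second line concerns integrable drifts. Butkovsky, L\^e and Mytnik \cite{BLM} constructed weak solutions for $b\in L_p$ under the optimal condition $\frac dp<\frac1H-1$ and suggested that this condition should give well-posedness. Butkovsky, L\^e and Matsuda \cite{BLMa} confirmed this for $H<\frac12$ under additional assumptions that make Girsanov's theorem available. They left the case $H>\frac12$ open, expecting that some Sobolev regularity is needed there. In the negative direction, Hess-Childs and Rowan \cite{HR} showed that the Catellier--Gubinelli exponent is sharp for \emph{time-dependent} drifts.

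The following heuristic explains how the two lines fit together. Let $b_\ell$ be the part of $b$ that oscillates on the length scale $\ell$. The noise crosses this length in time $\ell^{1/H}$, and it dominates the drift if $\ell^{1/H}\|b_\ell\|_{L_\infty}\ll\ell$. For $b\in\B^\beta_p$ this is the subcriticality condition
\begin{equation}\label{sub}
\beta_\infty:=\beta-\frac dp>1-\frac1H.
\end{equation}
The distance between two solutions, on the other hand, is governed by $\int\nabla b_\ell(X_r)\,dr$. This integral is a sum of $\ell^{-1/H}$ almost uncorrelated terms, so its variance is of order $\ell^{1/H-2}$ times the \emph{mean square} of $b_\ell$. What matters here is the local $L_2$-regularity of $b$, that is,
\begin{equation}\label{beta2}
\beta_2:=\beta-d\Bigl(\frac1p-\frac12\Bigr)_+.
\end{equation}
The variances are summable over dyadic $\ell$ if $\beta_2>1-\frac1{2H}$. Below this value they blow up, and two solutions should separate like two particles in a rough Kraichnan flow \cite{LJR}.

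We prove both halves of this prediction. The positive half covers distributions whose H\"older regularity is arbitrarily close to the scaling value $1-\frac1H$; for these even weak existence was unknown. It also covers Sobolev drifts for $H>\frac12$, which together with the negative half answers the question in \cite{BLMa}. The negative half holds for every $H$, for time-independent drifts and for every initial point.

Let us comment on the methods. We use neither sewing lemmas nor a change of measure that removes the drift. The basic estimate (Lemma~\ref{L:cancel}) bounds the integral of one Littlewood--Paley block of $b$ along the solution by two $L_2$-norms in time: that of the block, and that of the error made in predicting the drift term over a short lag. This estimate closes on itself (Proposition~\ref{P:apriori}). Uniqueness then comes from the linearized equation, treated in $q$-variation with $q<2$. We take this last idea from \cite{BLMa}, where the exponent \eqref{beta2} appears for $L_p$ drifts. Predicting the drift term rather than freezing it is in the spirit of \cite{Ger}. In dimension one we follow \cite{NO,BM} in using a comparison argument, but we combine it with a small Cameron--Martin shift and need no weak uniqueness.

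The counter-example relies, like the one in \cite{HR}, on a central limit effect. For a time-independent drift, however, all scales act at once. We handle them by proving an approximate It\^o formula for the difference of two solutions (Proposition~\ref{P:ito}), whose generator is that of the Kraichnan two-point motion. The proof is a quantitative form of the perturbed test function method; see \cite{HL} for related diffusion limits involving fBM. The sparse vortices from which the drift is built resemble the intermittent blocks of convex integration \cite{BV}.

Section~\ref{S:main} states the results. Section~\ref{S:tools} collects the tools and Section~\ref{S:key} the key bounds. The theorems are proved in Section~\ref{S:proofs}. Two Gaussian estimates are placed in the Appendix.

\textbf{Convention on constants}. The letters $C,c$ stand for positive constants that may depend on all fixed parameters. The letter $K$, which appears in exponents, stands for a constant that depends \emph{only on $H$ and $d$}. All of them may change between lines. Replacing $[0,1]$ by another time interval affects only $C$ and $c$.

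\section{Main results}\label{S:main}

We start with notation. Fix a smooth radial function $\vartheta$ that equals $1$ for $|\zeta|\le2$ and $0$ for $|\zeta|\ge\frac94$. Put $\ell_k:=2^{-k}$, let $S_k$ be the Fourier multiplier $\vartheta(\ell_k\zeta)$, and let $\Delta_0:=S_0$, $\Delta_k:=S_k-S_{k-1}$. We write $b_k:=\Delta_kb$. The space $\B^\beta_p$, $\beta\in\R$, $p\in[1,\infty]$, has the norm $\sup_k\ell_k^{-\beta}\|b_k\|_{L_p(\R^d)}$, and $\C^\beta:=\B^\beta_\infty$. It contains $L_p$ if $\beta=0$, and all finite measures if $\beta=0$, $p=1$. By $P_t$ we denote convolution with the Gaussian density of covariance $tI$, by $\Ba(x,r)$ a ball, and by $e_1$ the first basis vector. For a path $f$ we put $f_{s,t}:=f_t-f_s$.

We abbreviate $W:=W^H$; each coordinate of $W_{s,t}$ has variance $|t-s|^{2H}$. As in \cite{NO,BLM}, $W$ is an $(\F_t)$-fBM if
\begin{equation}\label{WB}
W_t=\int_0^tK_H(t,r)\,dB_r
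\end{equation}
for an $(\F_t)$-Brownian motion $B$, where $K_H$ is the Molchan--Golosov kernel. The processes $W$ and $B$ generate the same filtration.

\begin{definition}[{\cite[Definition~2.2]{BLM}}]\label{D:sol}
Let $b\in\B^\beta_p$. A \emph{weak regularized solution} of \eqref{SDE} is a continuous process $X$, adapted to a complete filtration $(\F_t)$ for which $W$ is an $(\F_t)$-fBM, with the following property. Whenever $b^n\in\C^\infty_b$ are bounded in $\B^\beta_p$ and converge to $b$ in $\B^{\beta'}_p$ for all $\beta'<\beta$, the processes $x+\int_0^\cdot b^n(X_r)\,dr+W$ converge to $X$ uniformly in probability. The solution is \emph{strong} if it is adapted to the completed filtration of $W$.
\end{definition}

As usual for distributional drifts, we work in a regularity class. Ours does not depend on $\beta$ or $p$.

\begin{definition}
A solution is in the class $\V$ if $\psi:=X-W$ is a.s.\ $(H+\delta)$-H\"older for some constant $\delta>0$ and, for each $\gamma<1+H$,
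$$\sup_{0<h<1}h^{-\gamma}\int_h^1|\psi_{r-h,r}|^2\,dr<\infty\quad\text{a.s.}$$
We call \eqref{SDE} \emph{strongly well-posed} if for every $x$ it has a strong solution in $\V$, and any two weak solutions in $\V$ with the same $x$ and $W$ coincide, even if their filtrations differ.
\end{definition}

\begin{remark}\label{R:class}
The class $\V$ contains the class used in \cite{BM}. It also contains every solution for which $\psi$ is $(H+\delta)$-H\"older and of finite variation. Suppose that $b\in L_p$ with $\frac dp<\frac1H-1$. By \cite[Theorem~2.5]{BLM}, classical weak solutions exist, each of them is a regularized solution, and the variation of $\psi$ on $[s,t]$ has all moments of order $(t-s)^{1-Hd/p}$. So for such drifts \emph{every} classical weak solution lies in $\V$. By the Besov embedding, this applies to all $b\in\B^\beta_p$ with $\beta>0$ and \eqref{sub}. For a finite measure and $H<\frac1{d+1}$, every regularized solution with $\psi$ of finite variation lies in $\V$ by \cite[Theorem~2.14]{BLM}.
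\end{remark}

Recall $\beta_\infty$ and $\beta_2$ from \eqref{sub} and \eqref{beta2}. In the next three theorems $H\in(0,1)$, $\beta\in\R$ and $p\in[1,\infty]$ satisfy
\begin{equation}\label{weakcond}
\beta_\infty>1-\frac1H,\qquad\beta_2>\frac12-\frac1{2H}.
\end{equation}

\begin{theorem}\label{T:weak}
Assume \eqref{weakcond}. For every $b\in\B^\beta_p$ and $x\in\R^d$, equation \eqref{SDE} has a weak regularized solution in $\V$.
\end{theorem}

For $\beta=0$, condition \eqref{weakcond} reduces to the condition $\frac dp<\frac1H-1$ of \cite{BLM}. For $p=\infty$ it is the condition of \cite{GG}, and for $H=\frac12$, $p\ge2$ it matches the range of \cite{FIR,ZZ}. Our main result consists of the following two theorems.

\begin{theorem}\label{T:strong}
Assume \eqref{weakcond} and let $b\in\B^\beta_p$. Equation \eqref{SDE} is strongly well-posed in each of the following cases:
\begin{enumerate}
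\item[\rm(i)] $d\ge1$ and $\beta_2>1-\frac1{2H}$;
\item[\rm(ii)] $d=1$ and $\beta_2>\frac12-\frac1{2H}+\frac H{p\vee2}$.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{T:no}
Assume \eqref{weakcond}, $d\ge2$ and $\beta_2<1-\frac1{2H}$. There is a divergence-free $b\in\B^\beta_p$ with the following property. For every $x\in\R^d$, every weak regularized solution $X$ in $\V$ and almost every $t\in[0,1]$, the conditional law of $X_t$ given $W$ has a.s.\ no atoms. In particular, \eqref{SDE} has no strong solution in $\V$, and pathwise uniqueness fails.
\end{theorem}

The spaces $\B^\beta_p$ grow as $\beta$ decreases, so the lower bound on $\beta_2$ in Theorem~\ref{T:no} is no real restriction. We now spell out the consequences for three families of drifts.

\begin{corollary}[H\"older--Besov drifts]\label{C:holder}
Let $H\in(0,1)$. If $d=1$, equation \eqref{SDE} is strongly well-posed for all $b\in\C^\beta$ with $\beta>\frac12-\frac1{2H}$. If $d\ge2$, the exponent $1-\frac1{2H}$ of Catellier and Gubinelli cannot be lowered, even for time-independent divergence-free drifts.
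\end{corollary}

The one-dimensional statement is due to Bass and Chen \cite{BC} for $H=\frac12$. For $H<\frac12$ it was obtained in part of the range in \cite{BM}. For $H>\frac12$ it includes all bounded drifts, which were known for $H<\frac{1+\sqrt5}4$ \cite{WA}, and in particular the sign drift of \cite{SM}. The examples of \cite{HR} are time-dependent and smooth for $t>0$; they give pathwise non-uniqueness for $H\ge\frac12$ and an instability estimate for $H<\frac12$.

\begin{corollary}[Sobolev drifts]
Let $H>\frac12$, $p\ge2$, $\beta>0$, and assume \eqref{sub}. If $\beta>1-\frac1{2H}$, then for every $b\in\B^\beta_p$ equation \eqref{SDE} has a strong solution, pathwise unique among all classical weak solutions. If $\beta<1-\frac1{2H}$ and $d\ge2$, then for some $b\in\B^\beta_p$ it has no strong solution.
\end{corollary}

\begin{corollary}[Integrable drifts]\label{C:Lp}
Let $\frac dp<\frac1H-1$. If $\frac1H>2+2d(\frac1p-\frac12)_+$, then for every $b\in L_p$ equation \eqref{SDE} has a strong solution, pathwise unique among all classical weak solutions. If the opposite strict inequality holds and $d\ge2$, then for some $b\in L_p$ it has no strong solution.
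\end{corollary}

All three corollaries are immediate from the theorems and Remark~\ref{R:class}; for the last assertion take a small $\beta>0$ in Theorem~\ref{T:no}. The positive part of Corollary~\ref{C:Lp} removes the condition $p\ge2Hd$ of \cite{BLMa}. Finite measures give strong well-posedness for $H<\frac1{d+2}$, and for $d\ge2$ this fails when $\frac1{d+2}<H<\frac1{d+1}$. As a purely distributional example, a derivative of order $n$ of a finite measure is allowed if $\frac1H>2n+d+2$, whereas the embedding into $\C^\beta$ requires $\frac1H>2n+2d+2$.

\begin{remark}
We do not treat the endpoint cases, time-dependent drifts or path-by-path uniqueness; for the last two see \cite{GG,BLMa}. For measures on the line, Theorem~\ref{T:strong}(ii) gives the range $H<\sqrt2-1$. This improves the bound $(\sqrt{13}-3)/2$ of \cite{BLM} but does not reach the range $H<\frac12$ conjectured there.
\end{remark}

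All the proofs rest on one object: a pair of solutions driven by the same noise, the second of which has an additional small constant drift $\lambda e_1$. Corollary~\ref{C:diff} controls their difference $v$. In case (i) of Theorem~\ref{T:strong} it gives $v=0$ for $\lambda=0$. In case (ii) it gives $v\ge0$ for $\lambda>0$. For the drift of Theorem~\ref{T:no} we show that $v$ stays away from zero uniformly in $\lambda$. The extra drift can be absorbed in the noise, and this allows us to let $\lambda\to0$.

\section{Tools}\label{S:tools}

Throughout, $\eta>0$ is a sufficiently small parameter and
$$h_k:=\ell_k^{(1-\eta)/H},\qquad\frac1q:=\frac12+\eta.$$
An event depending on $\ell\in(0,1]$ holds \emph{with overwhelming probability} ($\ell$-w.o.p.) if its complement has probability at most $C_m\ell^m$ for every $m$. In proving such a statement we may assume that $\ell$ is small, absorb constants and logarithms into $\ell^{-\eta}$, and intersect polynomially many events.

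Let $\E^s:=\E[\,\cdot\,|\F_s]$ and $V_{s,t}:=W_t-\E^sW_t$. The Gaussian process $(V_{s,t})_{t\ge s}$ is independent of $\F_s$. The variance $\sigma(s,t)^2$ of each coordinate satisfies
\begin{equation}\label{lnd}
c(t-s)^H\le\sigma(s,t)\le(t-s)^H,
\end{equation}
see \cite[Proposition~B.2]{BLM}. By Kolmogorov's criterion, $\sup_{t\in[s,s+h]}(|V_{s,t}|+|W_{s,t}|)$ has all moments of order $h^H$. Hence $\ell_k$-w.o.p.
\begin{equation}\label{Wmod}
|W_{s,t}|\le\ell_k^{1-2\eta}\quad\text{whenever }|t-s|\le h_k.
\end{equation}

\subsection{Blocks and envelopes}

For $f\ge0$ and $\nu\ge0$ put
$$[f]_\nu:=\sup_{0<r\le1}r^\nu\|P_{r^2}f\|_{L_\infty},\qquad\|b\|_{\alpha,\nu}:=\sup_k\ell_k^{-\alpha}\bigl[|b_k|^2\bigr]_\nu^{1/2}.$$
The first quantity is comparable to $\sup_{x,\,r\le1}r^{\nu-d}\int_{\Ba(x,r)}f$, so the second is a Besov--Morrey norm \cite{KY}. We call $(\alpha,\nu)$ \emph{admissible} if
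$$0\le\nu<\frac1H,\qquad\frac12-\frac1{2H}<\alpha<1,\qquad\mu:=\frac1H-1-\Bigl(\frac\nu2-\alpha\Bigr)_+>0,$$
and we then set
$$\kappa:=1-H\nu>0,\qquad\xi:=2-2\alpha-\frac1H<1.$$

\begin{lemma}\label{L:emb}
Under \eqref{weakcond} there are an admissible $(\alpha,\nu)$ and $\beta'<\beta$ such that $\|f\|_{\alpha,\nu}\le C\|f\|_{\B^{\beta'}_p}$. One can arrange $\xi<0$ in case (i) of Theorem~\ref{T:strong}, and $\xi<\kappa$ in case (ii).
\end{lemma}

\begin{proof}
Let $\bar p\ge p\vee2$ and $\nu=2d/\bar p$. Bernstein's inequality and the bound $[f]_\nu\le C\|f\|_{L_{\bar p/2}}$ give the embedding for every $\alpha<\beta_\infty+\frac\nu2$. If $\frac{2d}{p\vee2}<\frac1H$, take $\bar p=p\vee2$, so that $\beta_\infty+\frac\nu2=\beta_2$. Otherwise take $\nu$ slightly below $\frac1H$, so that $\beta_\infty+\frac\nu2>1-\frac1{2H}$. In both cases take $\alpha$ slightly below $\min(1,\beta_\infty+\frac\nu2)$.
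\end{proof}

From now on $(\alpha,\nu)$ is admissible. Let $\phi_\ell(x):=\ell^{-d}(1+|x|/\ell)^{-d-1}$. For $f\ge0$ the function $\bar f:=f*\phi_\ell$ satisfies
\begin{equation}\label{conv}
\bar f(x+y)\le(1+|y|/\ell)^{d+1}\bar f(x),\qquad[\bar f]_\nu\le C[f]_\nu,\qquad\bar f\le C\ell^{-\nu}[f]_\nu.
\end{equation}
The last bound holds because the first one gives $\bar f\le CP_{\ell^2}\bar f$.

A \emph{block of scale} $\ell=\ell_k$ is a function $g$ whose spectrum lies in the support of the symbol of $\Delta_k$. Given a number $N>0$ with $[|g|^2]_\nu\le N^2$, its \emph{envelope} is $g^*:=(|g|^2*\phi_\ell)^{1/2}+N$. Since $g$ is reproduced by a Schwartz kernel of width $\ell$, the Cauchy--Schwarz inequality and \eqref{conv} give
\begin{equation}\label{env}
\begin{gathered}
|\nabla^ng|\le C_n\ell^{-n}g^*,\qquad g^*(x+y)\le(1+|y|/\ell)^dg^*(x),\\
[(g^*)^2]_\nu\le CN^2,\qquad N\le g^*\le CN\ell^{-\nu/2}.
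\end{gathered}
\end{equation}
For $g=b_k$ we always take $N=(1+\|b\|_{\alpha,\nu})\ell_k^\alpha$. In particular,
\begin{equation}\label{Skb}
\ell_k^{1/H}\|S_kb\|_{L_\infty}\le C(k+1)\ell_k^{1+\mu}.
\end{equation}
Finally, by \cite[Lemma~2.4]{BCD}, a block of scale $\ell_k$ with $k\ge1$ satisfies
\begin{equation}\label{heat}
\|P_{\sigma^2}g\|_{L_\infty}\le Ce^{-c\sigma^2/\ell_k^2}\|g\|_{L_\infty}.
\end{equation}

\subsection{Occupation and cancellation bounds}

The first lemma says that an adapted perturbation smoother than $W$ does not spoil the heat kernel bound. Gaussian bounds for solutions of singular equations were obtained by other means in \cite{AGRT}.

\begin{lemma}\label{L:occ}
Let $a\in(0,1]$ and $\delta>0$. Let $z$ be an adapted process with $|z_{s,t}|\le|t-s|^{H+\delta}$ whenever $|t-s|\le a$, and put $Z:=W+z$. Let $f\ge0$ be bounded and continuous. Then $\ell$-w.o.p., with constants independent of $a$, $z$ and $f$,
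\begin{equation}\label{occ}
\int_s^tf(Z_r)\,dr\le\ell^{-\eta}[f]_\nu(t-s)^\kappa\quad\text{whenever }\ell^{1/H}\le t-s\le a.
\end{equation}
If $f=(g^*)^2$ for a block $g$ of scale at least $\ell$, then \eqref{occ} holds for all $t-s\le a$.
\end{lemma}

\begin{proof}
Fix $s<t\le s+a$. Put $s_n:=t-2^{-n}(t-s)$, $\sigma_n:=\sigma(s_n,t)$ and $Y_n:=\E^{s_n}W_t+z_{s_n}$. If $|e|\le\theta\sqrt u$, then $|y+e|^2\ge|y|^2/(1+\theta)-\theta u$, and therefore
$$P_uf(\cdot+e)\le e^{(d+1)\theta/2}P_{(1+\theta)u}f.$$
By \eqref{lnd}, $|z_{s_n,s_{n+1}}|\le\theta_n\sigma_{n+1}$ with $\theta_n:=C2^{-n\delta}$. Thus for any $u\ge\sigma_{n+1}^2$,
$$\E^{s_n}P_uf(Y_{n+1})\le e^{(d+1)\theta_n/2}P_{u'}f(Y_n),\qquad u':=(1+\theta_n)u+\sigma_n^2-\sigma_{n+1}^2\ge\sigma_n^2.$$
We i\-te\-rate this backwards and use $\sum\theta_n<\infty$ to get
$$\E^sf(W_t+z_{s_n})=\E^sP_{\sigma_n^2}f(Y_n)\le C\|P_{\sigma_0^2}f\|_{L_\infty}.$$
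Letting $n\to\infty$ yields $\E^sf(Z_t)\le C[f]_\nu(t-s)^{-H\nu}$. Expanding the power and conditioning successively, we obtain
$$\E\Bigl(\int_s^tf(Z_r)\,dr\Bigr)^m\le m!\,\bigl(C[f]_\nu(t-s)^\kappa\bigr)^m.$$
A union bound over dyadic intervals gives \eqref{occ}. For $f=(g^*)^2$ and $t-s\le\ell^{1/H}$, use the supremum bound in \eqref{conv}.
\end{proof}

\begin{lemma}\label{L:cancel}
Let $k\ge1$, $\ell=\ell_k$, $h=h_k$, and let $g$ be a block of scale $\ell$. Let $z,\wh z$ be continuous processes such that $\wh z_r$ is $\F_{(r-h)_+}$-measurable for each $r$. Put $Z:=W+z$ and $e:=|z-\wh z|$. Then $\ell$-w.o.p., for every interval $I$ on which $e\le\ell$,
$$\Bigl|\int_Ig(Z_r)\,dr\Bigr|\le\ell^{-K\eta}\|g^*(Z)\|_{L_2(I)}\bigl(h^{1/2}+\ell^{-1}\|e\|_{L_2(I)}\bigr).$$
\end{lemma}

\begin{proof}
Put $\wh Z:=W+\wh z$. Where $e\le\ell$, \eqref{env} gives $|g(Z)-g(\wh Z)|\le C\ell^{-1}g^*(Z)e$ and $g^*(\wh Z)\le Cg^*(Z)$. So it suffices to show that $\ell$-w.o.p., for all $I$,
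\begin{equation}\label{mart}
\Bigl|\int_Ig(\wh Z_r)\,dr\Bigr|\le\ell^{-K\eta}h^{1/2}\|g^*(\wh Z)\|_{L_2(I)}.
\end{equation}
Let $t_i:=ih/2$ and $I_i:=[t_i,t_{i+1}]$. On intervals of length at most $h$, \eqref{mart} is the Cauchy--Schwarz inequality. We may thus assume that $I$ is a union of intervals $I_i$ with $i\ge1$. Define
$$U_i:=\int_{I_i}g(\wh Z_r)\,dr,\qquad a_i:=\int_{I_i}g^*(\E^{t_{i-1}}W_r+\wh z_r)\,dr,\qquad\Omega_i:=\Bigl\{\sup_{r\in I_i}|V_{t_{i-1},r}|\le\ell^{1-2\eta}\Bigr\}.$$
The variable $a_i$ is $\F_{t_{i-1}}$-measurable and $hN/2\le a_i\le ChN\ell^{-\nu/2}$. The event $\Omega_i$ is independent of $\F_{t_{i-1}}$ and holds $\ell$-w.o.p. On $\Omega_i$, by \eqref{env},
\begin{equation}\label{ai}
|U_i|\le\ell^{-K\eta}a_i,\qquad a_i^2\le\ell^{-K\eta}h\|g^*(\wh Z)\|_{L_2(I_i)}^2.
\end{equation}
Let $\bar U_i:=U_i1_{\Omega_i}$. Since $\sigma(t_{i-1},r)\ge c\ell^{1-\eta}$ for $r\in I_i$, \eqref{heat} shows that $|\E^{t_{i-1}}\bar U_i|\le C_m\ell^ma_i$ for all $m$.

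The variables $\bar U_i-\E^{t_{i-1}}\bar U_i$ with $i$ of a given parity are martingale differences, bounded by the predictable quantities $2\ell^{-K\eta}a_i$. Fix a range of indices and $A>0$. By the Azuma--Hoeffding inequality, the probability that $\sum a_i^2\le A$ while the sum of these differences exceeds $\ell^{-(K+1)\eta}\sqrt A$ is at most $C\exp(-c\ell^{-2\eta})$. Take a union bound over all ranges and over the $O(\log\ell^{-1})$ relevant dyadic values of $A$. We get $|\sum U_i|\le\ell^{-K\eta}(\sum a_i^2)^{1/2}$ for all ranges, $\ell$-w.o.p. Together with \eqref{ai} this is \eqref{mart}.
\end{proof}

\subsection{Linear Young equations}

We use Young's inequality \cite[Theorem~6.8]{FV}: since $q<2$, the $q$-variation of $\int_s^\cdot f\,dR$ on $[s,t]$ is at most $C(|f_s|+\|f\|_{q\text{-var}})\|R\|_{q\text{-var}}$. We say that a path $R$ is \emph{dominated} by a continuous nondecreasing function $w$ if
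$$|R_{s,t}|\le w_{s,t}^{1/q}+w_{s,t}\quad\text{for all }s\le t.$$

\begin{lemma}\label{L:young}
Let $\rho,\lambda\ge0$. Let a matrix-valued path $R$ and a vector-valued path $U$ be dominated by $w$. Let $v$ be a continuous path of finite $q$-variation such that $v_{s,t}=\int_s^tdR_r\,v_r+\rho U_{s,t}+\lambda(t-s)e_1$. There are $c,C$, depending only on $q$ and $d$, such that $w_{s,t}\le c$ implies
\begin{equation}\label{young}
|v_{s,t}-\lambda(t-s)e_1|\le C\bigl(|v_s|+\rho+\lambda(t-s)\bigr)w_{s,t}^{1/q}.
\end{equation}
\end{lemma}

\begin{proof}
Let $A$ be the $q$-variation of $r\mapsto v_r-\lambda re_1$ on $[s,t]$. If $w_{s,t}\le1$, Young's inequality gives $A\le C(|v_s|+A+\lambda(t-s)+\rho)w_{s,t}^{1/q}$. For small $c$ the term with $A$ on the right can be absorbed.
\end{proof}

\subsection{Shifted copies of a solution}

Let $\|b\|_{\alpha,\nu}<\infty$. In the proofs, a \emph{solution with drift $b$} is an adapted process $X$ in the class $\V$ such that $x+\int_0^\cdot S_nb(X_r)\,dr+W\to X$ uniformly in probability. Every regularized solution in $\V$ is of this kind; the converse is shown in Section~\ref{S:weak}. For $\lambda\in[0,1]$, a \emph{$\lambda$-pair} consists of solutions $X$ and $Y$ with drifts $b$ and $b+\lambda e_1$ that share the initial point, the noise and the filtration.

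The kernel $K_H$ is positive and homogeneous of degree $H-\frac12$, so $\int_0^tK_H(t,r)r^{1/2-H}dr$ is a positive multiple of $t$. Hence there is a Cameron--Martin path $\mathsf g$ such that replacing $B$ by $B+\lambda\mathsf g$ in \eqref{WB} replaces $W_t$ by $W_t+\lambda te_1$.

\begin{lemma}\label{L:shift}
Let $X^1,X^2$ be solutions with drift $b$ and initial point $x$, possibly on different spaces. Let $\Pi^i(B,\cdot)$ be the conditional law of $X^i$ given its Brownian motion. Take a Brownian motion $B$ and, given $B$, independent paths $X$ and $Y^\lambda$ with laws $\Pi^1(B,\cdot)$ and $\Pi^2(B+\lambda\mathsf g,\cdot)$. Then $(X,Y^\lambda)$ is a $\lambda$-pair, and it converges in law to $(X,Y^0)$ as $\lambda\to0$.
\end{lemma}

\begin{proof}
The restriction of $\Pi^i(B,\cdot)$ to $[0,t]$ depends a.s.\ only on $B|_{[0,t]}$. By the Cameron--Martin theorem the same is true after the shift. As in the proof of the Yamada--Watanabe theorem \cite[Section~5.3.D]{KS}, $B$ is then a Brownian motion in the filtration generated by $(B,X,Y^\lambda)$. The law of $(Y^\lambda,B+\lambda\mathsf g)$ is equivalent to that of $(X^2,B)$. Almost sure properties and convergence in probability therefore carry over, and $Y^\lambda$ is a solution with drift $b+\lambda e_1$. Finally, $F(B+\lambda\mathsf g)\to F(B)$ in $L_1(\Omega)$ for every bounded measurable $F$. Hence $\E f_1(X)f_2(Y^\lambda)\to\E f_1(X)f_2(Y^0)$ for bounded continuous $f_1,f_2$.
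\end{proof}

\section{Key integral bounds}\label{S:key}

Let $X=W+\psi$ be a solution with drift $b$. For $r\in[0,1]$ put $r_k:=(r-h_k)_+$ and define the prediction of $\psi$ and its error by
$$\wh\psi^k_r:=\psi_{r_k}+(r-r_k)S_kb(X_{r_k}),\qquad e_k(r):=|\psi_r-\wh\psi^k_r|.$$
In this section constants depend on $b$ only through an upper bound for $\|b\|_{\alpha,\nu}$. They do not depend on the solution.

\begin{proposition}\label{P:apriori}
Let $\delta:=H\mu/2$. Then $\psi$ is a.s.\ H\"older with an exponent larger than $H+\delta$, and $\ell_k$-w.o.p.
\begin{gather}
|\psi_{s,t}|\le\tfrac12|t-s|^{H+\delta}\quad\text{whenever }|t-s|\le\ell_k^\eta,\label{holder}\\
\sup_re_k(r)\le\ell_k,\qquad\|e_k\|^2_{L_2(s,t)}\le\ell_k^{2\alpha+2/H-K\eta}(t-s)^\kappa\quad\text{for all }s<t.\label{ek}
\end{gather}
\end{proposition}

\begin{proof}
\textbf{Step 1: stopping.} Take $\delta'\in(0,\delta]$ such that $\psi$ is a.s.\ H\"older with an exponent larger than $H+\delta'$, and fix a large $k_0$. The quantity
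$$\sup\bigl\{|\psi_{s,u}|/(u-s)^{H+\delta'}:\ s<u\le t,\ u-s\le h_{k_0}\bigr\}$$
is continuous in $t$. Let $\tau$ be the first time it equals $1$, with $\tau:=1$ if there is no such time. By \eqref{Skb}, $e_j\le\ell_j$ on $[0,\tau]$ for $j\ge k_0$.

Apply Lemma~\ref{L:occ} to $\psi_{\cdot\wedge\tau}$ and Lemma~\ref{L:cancel} to $\psi$, $\wh\psi^j$. We find that $\ell_{k_0}$-w.o.p.\ \eqref{Wmod} holds for all $k\ge k_0$ and, for all intervals $I\subset[0,\tau]$ with $|I|\le h_{k_0}$,
\begin{align}
\|b_j^*(X)\|_{L_2(I)}&\le\ell_{j\vee k_0}^{-K\eta}\,\ell_j^\alpha|I|^{\kappa/2},&&j\ge0,\label{in1}\\
\Bigl|\int_Ib_j(X_r)\,dr\Bigr|&\le\ell_j^{-K\eta}\|b_j^*(X)\|_{L_2(I)}\bigl(h_j^{1/2}+\ell_j^{-1}\|e_j\|_{L_2(I)}\bigr),&&j\ge k_0.\label{in2}
\end{align}
Steps 2 and 3 take place on this event and are deterministic.

\textbf{Step 2: a closed inequality.} Let $k\ge k_0$ and $r\le\tau$. On $[r_k,r]$ the path $X$ moves by at most $2\ell_k^{1-2\eta}$. So the equation and \eqref{env} give
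\begin{equation}\label{split}
e_k(r)\le\ell_k^{1-K\eta}\sum_{j\le k}\ell_j^{-1}\int_{r_k}^rb_j^*(X_u)\,du+\sum_{j>k}\Bigl|\int_{r_k}^rb_j(X_u)\,du\Bigr|.
\end{equation}
Fix $a\le h_{k_0}$. For $k$ with $h_k\le a$, let $x_k$ be the supremum of $\|e_k\|_{L_2(I)}$ over $I\subset[0,\tau]$ with $|I|\le a$. We take the $L_2(I)$-norm of \eqref{split}, using $\int_I\int_{r_k}^rf\,du\,dr\le h_k\int_{I^+}f$ for $f\ge0$. Here $I^+$ is $I$ extended to the left by $h_k$, so it is a union of two intervals of length at most $a$.

By \eqref{in1} and $\alpha<1$, the first sum contributes at most $\ell_k^{\alpha-K\eta}h_ka^{\kappa/2}$. By \eqref{in1} and \eqref{in2}, the $j$th term of the second sum contributes at most
$$\ell_j^{\alpha-K\eta}\bigl(h_j^{1/2}h_k^{1/2}a^{\kappa/2}+\ell_j^{-1}h_k^{(1+\kappa)/2}x_j\bigr).$$
Since $\alpha+\frac1{2H}>0$, we arrive at
\begin{equation}\label{closed}
x_k\le\ell_k^{\alpha+1/H-K\eta}a^{\kappa/2}+(\Lambda x)_k,\qquad(\Lambda x)_k:=\ell_k^{1/H-\nu/2}\sum_{j>k}\ell_j^{\alpha-1-K\eta}x_j.
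\end{equation}
If $\gamma>1-\alpha+K\eta$, then $\Lambda$ maps the sequence $(\ell_j^\gamma)$ to a sequence bounded by $C\ell_k^{\gamma+\mu-K\eta}\le\frac12\ell_k^\gamma$. Because $\alpha>\frac12-\frac1{2H}$, this applies both to $\gamma=\alpha+\frac1H-K\eta$ and to $\gamma_0:=\frac{1+H}{2H}-K\eta$.

We have $e_j(r)\le|\psi_{r_j,r}|+h_j|S_jb(X_{r_j})|$. The definition of $\V$ and \eqref{in1} therefore give $x_j\le C(\omega)\ell_j^{\gamma_0}$, so that $\Lambda^nx\to0$. Iterating \eqref{closed}, we obtain
\begin{equation}\label{xk}
\|e_k\|_{L_2(I)}\le2\ell_k^{\alpha+1/H-K\eta}a^{\kappa/2},\qquad I\subset[0,\tau],\quad|I|\le a,\quad h_k\le a\le h_{k_0}.
\end{equation}

\textbf{Step 3: short intervals.} Let $k\ge k_0$, $I\subset[0,\tau]$ and $|I|\le h_k$. Insert \eqref{in1} and \eqref{xk} with $a=h_k$ into \eqref{in2}. Since $2\alpha+\frac1H-1>0$, we get
\begin{equation}\label{tail}
\sum_{j>k}\Bigl|\int_Ib_j(X_r)\,dr\Bigr|\le\sum_{j>k}\ell_j^{\alpha-K\eta}h_k^{\kappa/2}\bigl(\ell_j^{\frac1{2H}}+\ell_j^{\alpha+\frac1H-1}h_k^{\kappa/2}\bigr)\le\ell_k^{\frac1H+\alpha-\frac\nu2-K\eta}.
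\end{equation}
By \eqref{split} and \eqref{env}, the same bound holds for $e_k(r)$ pointwise. This extends \eqref{xk} to $a<h_k$. Moreover, \eqref{tail} and \eqref{Skb} show that for $s,t\le\tau$ with $h_{k+1}<t-s\le h_k$,
$$|\psi_{s,t}|\le\ell_k^{1+\mu-K\eta}\le\tfrac12(t-s)^{H+3H\mu/4}.$$
Consequently $\tau=1$.

\textbf{Step 4: conclusion.} As $k_0$ is arbitrary, $\psi$ is a.s.\ $(H+\frac34H\mu)$-H\"older. We may therefore repeat the argument with $\delta'=\delta$, and now the constants do not depend on the solution. Given $k$, let $k_0$ be the largest index with $h_{k_0}\ge\ell_k^\eta$. An event that holds $\ell_{k_0}$-w.o.p.\ also holds $\ell_k$-w.o.p., and every interval is a union of at most $1+\ell_k^{-\eta}$ intervals of length at most $h_{k_0}$. This gives \eqref{holder} and \eqref{ek}.
\end{proof}

Now let $(X,Y)$ be a $\lambda$-pair, and put $Z^\theta:=(1-\theta)X+\theta Y$ for $\theta\in[0,1]$. Stop $Z^\theta-W$ when its H\"older quotient on intervals of length at most $\ell_k^\eta$ reaches $1$. By \eqref{holder}, $\ell_k$-w.o.p.\ this does not happen. So Lemma~\ref{L:occ} shows that $\ell_k$-w.o.p.
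\begin{equation}\label{occ2}
\int_0^1f(Z^\theta_r)\,dr\le\ell_k^{-K\eta}[f]_\nu,\qquad\int_s^tg^*(Z^\theta_r)^2\,dr\le\ell_k^{-K\eta}N^2(t-s)^\kappa\quad\text{for all }s<t.
\end{equation}
Here $f\ge0$ is any fixed bounded continuous function and $g$ is any fixed block of scale at least $\ell_k$.

For a nondecreasing process $w$, write $\|w\|_{m}$ for the $L_m(\Omega)$-norm of $\sup_{s<t}w_{s,t}/(t-s)^\kappa$.

\begin{proposition}\label{P:dom}
Let $g$ be a block of scale $\ell_k$ with $[|g|^2]_\nu^{1/2}\le C\ell_k^{\alpha-1}$. Then $\int_0^\cdot g(Z^\theta_r)\,dr$ is dominated by a process $w$ with $\|w\|_m\le C_m\ell_k^{-\xi-K\eta}$ for all $m$.
\end{proposition}

\begin{proof}
For $k=0$ the function $g$ is bounded and there is nothing to prove. Let $\ell=\ell_k$, $h=h_k$ and $N=C\ell^{\alpha-1}$. Apply Lemma~\ref{L:cancel} to $z=Z^\theta-W$, taking for $\wh z$ the same convex combination of the two predictions. With
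$$w_t:=\ell^{-K\eta}\int_0^t\bigl(h\,g^*(Z^\theta_r)^2+h^{-1}\ell^{-2}e(r)^2\bigr)\,dr$$
we get, $\ell$-w.o.p., $|\int_s^tg(Z_r^\theta)\,dr|\le w_{s,t}^{1/2}+w_{s,t}$. By \eqref{ek} and \eqref{occ2}, also $w_{s,t}\le\ell^{-\xi-K\eta}(t-s)^\kappa$.

Since $g^*\ge N$, the integral is also at most $\ell^{-K}w_{s,t}$. As $\min(w^{1/2},\ell^{-K}w)\le\ell^{-2K\eta}w^{1/q}$, multiplying $w$ by $\ell^{-K\eta}$ gives domination. On the exceptional event take $w_t:=t\|g\|_{L_\infty}\le C\ell^{-K}t$.
\end{proof}

We apply this to the difference $v:=Y-X$. Define
$$R^k_t:=\int_0^t\!\!\int_0^1\nabla b_k(Z^\theta_r)\,d\theta\,dr,\qquad U^k_t:=\ell_k^{-1}\int_0^t\bigl(b_k(Y_r)-b_k(X_r)\bigr)\,dr,$$
so that $\ell_kU^k=\int_0^\cdot dR^k\,v$. By Proposition~\ref{P:dom} and Jensen's inequality in $\theta$, the four paths $R^k$, $U^k$, $\ell_k^{-1}\int_0^\cdot b_k(X_r)\,dr$ and $\ell_k^{-1}\int_0^\cdot b_k(Y_r)\,dr$ are dominated by one process $w^k$ with
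\begin{equation}\label{wk}
\|w^k\|_m\le C_m\ell_k^{-\xi-K\eta}.
\end{equation}

\begin{corollary}\label{C:diff}
The series $v_t=\lambda te_1+\sum_k\ell_kU^k_t$ converges a.s.\ in $q$-variation. For every $\rho=\ell_n$, inequality \eqref{young} holds for $v$ with
$$w=w^{(\rho)}:=C\sum_{k\le n}\ell_k^{-\eta}w^k+C\sum_{k>n}\frac{\ell_k}\rho w^k,\qquad\|w^{(\rho)}\|_m\le C_m\rho^{-\xi_+-K\eta}.$$
\end{corollary}

\begin{proof}
Convergence and the moment bound follow from \eqref{wk} and $\xi<1$. By H\"older's inequality, $R:=\sum_{k\le n}R^k$ and $U:=\sum_{k>n}(\ell_k/\rho)U^k$ are dominated by $w^{(\rho)}$. Now apply Lemma~\ref{L:young}.
\end{proof}

\section{Proofs of the main results}\label{S:proofs}

\subsection{Weak existence}\label{S:weak}

\begin{proof}[Proof of Theorem~\ref{T:weak}]
Take $\alpha,\nu,\beta'$ from Lemma~\ref{L:emb}. Let $X$ be any solution whose drift has finite $\|\cdot\|_{\alpha,\nu}$-norm, and let $f\in\C^\infty_b$. Apply Proposition~\ref{P:dom} to the blocks $\ell_k^{-1}f_k/\|f\|_{\alpha,\nu}$, with $Y=X$. This gives
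\begin{equation}\label{linear}
\E\sup_t\Bigl|\int_0^tf(X_r)\,dr\Bigr|\le C\|f\|_{\alpha,\nu}\sum_k\ell_k\bigl(1+\ell_k^{-\xi-K\eta}\bigr)\le C\|f\|_{\B^{\beta'}_p}.
\end{equation}
With $f=b^n-S_jb$ and $j\to\infty$, we see that every solution with drift $b$ satisfies Definition~\ref{D:sol}.

Let $X^n=W+\psi^n$ solve the equation with the bounded Lipschitz drift $S_nb$. The norms $\|S_nb\|_{\alpha,\nu}$ are bounded, so the estimates of Section~\ref{S:key} are uniform in $n$. By \eqref{holder}, the laws of $(X^n,W,B)$ are tight. Let $(X,W,B)$ be a limit point and $\psi:=X-W$. Relation \eqref{WB} persists, because the law of $(W,B)$ does not depend on $n$. The independence of the future increments of $B$ from the past of $(X^n,B)$ also passes to the limit. So $W$ is an fBM in the filtration generated by $(X,B)$.

By \eqref{ek} and \eqref{occ2}, $\ell_k$-w.o.p.
$$\int_{h_k}^1|\psi^n_{r-h_k,r}|^2\,dr\le\ell_k^{2/H+2\min(\alpha,0)-K\eta}\le h_k^{1+H}.$$
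This inequality and \eqref{holder} define closed sets of paths, so they hold $\ell_k$-w.o.p.\ for $\psi$ as well. The $L_2$-norm of an increment is subadditive in the lag. Hence $X\in\V$ by the Borel--Cantelli lemma. Finally, by \eqref{linear},
$$\E\sup_t\Bigl|\psi^n_t-x-\int_0^tS_jb(X^n_r)\,dr\Bigr|\le C\|S_nb-S_jb\|_{\B^{\beta'}_p}\le C\ell_j^{\beta-\beta'},\qquad n\ge j.$$
Letting $n\to\infty$ and then $j\to\infty$ shows that $X$ is a solution with drift $b$.
\end{proof}

\subsection{Strong existence and uniqueness}

\begin{proof}[Proof of Theorem~\ref{T:strong}]
Take $(\alpha,\nu)$ from Lemma~\ref{L:emb}. Let $X^1,X^2$ be any two solutions and let $(X,Y^\lambda)$ be the pairs of Lemma~\ref{L:shift}. It suffices to show that $X=Y^0$. Indeed, $\Pi^1(B,\cdot)$ and $\Pi^2(B,\cdot)$ are then a.s.\ the same Dirac mass. So all weak solutions are given by one adapted functional of $B$, and a weak solution exists by Theorem~\ref{T:weak}.

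(i). Here $\xi<0$. For small $\eta$, the process $\bar w:=C\sum_k\ell_k^{-\eta}w^k$ is a.s.\ finite and continuous, and $w^{(\rho)}_{s,t}\le\bar w_{s,t}$ for all $\rho$. Take $\lambda=0$ and let $\rho\to0$ in \eqref{young}. We get $|v_{s,t}|\le C|v_s|$ whenever $\bar w_{s,t}\le c$. Since $v_0=0$, it follows that $v\equiv0$.

(ii). Here $d=1$ and $\xi<\kappa$. Let $\lambda>0$, fix $\gamma\in(\xi_+/\kappa,1)$ and put $T:=\rho^\gamma$. For small $\eta$, Corollary~\ref{C:diff} and the Borel--Cantelli lemma give $\sup_sw^{(\rho)}_{s,s+T}\to0$ a.s.\ as $\rho=\ell_n\to0$. Also $\rho/T\to0$. By \eqref{young}, a.s., for every $s<1$ with $v_s=0$,
$$v_{s+T}\ge\lambda T-(\rho+\lambda T)\,o(1)>0\quad\text{for all small dyadic }\rho.$$
If we had $v_t<0$ for some $t$, this would fail at the last zero of $v$ before $t$. Hence $X\le Y^\lambda$. Letting $\lambda\to0$ gives $X\le Y^0$. Exchanging the roles of $X^1$ and $X^2$ gives the reverse inequality.
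\end{proof}

\subsection{Construction of the counter-example}

Assume the hypotheses of Theorem~\ref{T:no}. We fix $\nu$ with
\begin{equation}\label{nu}
0<\nu<\min\Bigl(d,\frac1H\Bigr),\qquad1-\frac1{2H}+\nu\Bigl(\frac1p-\frac12\Bigr)>\beta.
\end{equation}
If $p\ge2$, any small $\nu$ will do. If $p<2$, then $\frac d2=\beta_2-\beta_\infty<\frac1{2H}$, and we take $\nu$ close to $d$. Let $\eps>0$ be small and put
$$\alpha:=1-\frac1{2H}-\frac\eps2,\qquad\varsigma:=1-\frac\nu d\in(0,1),\qquad L_k:=\ell_k^\varsigma.$$
Then $(\alpha,\nu)$ is admissible, $\xi=\eps$, and $\mu$ stays bounded away from zero as $\eps\to0$.

Write $\nabla^\perp:=(-\partial_2,\partial_1,0,\dots,0)$, and define $\zeta^\perp$ in the same way. Let $\Psi\ne0$ be a real radial Schwartz function with spectrum in $\{\frac54\le|\zeta|\le\frac32\}$. Let $\chi$ be the convolution of $(1+|\cdot|)^{-d-1}$ with a nonzero nonnegative Schwartz function with spectrum in $\Ba(0,1)$. Then $\chi$ is comparable to $(1+|x|)^{-d-1}$, and its derivatives obey the same upper bound. Define
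\begin{equation}\label{drift}
\Psi_k(x):=\ell_k^{\alpha-\nu/2+1}\sum_{z\in L_k\Z^d}\Psi\Bigl(\frac{x-z}{\ell_k}\Bigr),\qquad b:=\sum_{k\ge5}\nabla^\perp(\chi\Psi_k).
\end{equation}
Thus $b$ is divergence-free and consists of vortices of size $\ell_k$ placed at distance $L_k$ from one another. The $k$th term has its spectrum in $\{1.2\le\ell_k|\zeta|\le1.6\}$, so it coincides with $b_k=\Delta_kb$.

The function $\sum_z(1+|x-z|/\ell_k)^{-d-1}$ is bounded. Its average over a ball of radius $r\le1$ is at most
$$C\min\bigl(1,(\ell_k/r)^d+(\ell_k/L_k)^d\bigr)\le C(\ell_k/r)^\nu.$$
Therefore $\|b\|_{\alpha,\nu}<\infty$ and $\|b_k\|_{L_p}\le C\ell_k^{\alpha-\nu/2+\nu/p}$. By \eqref{nu}, $b\in\B^\beta_p$ for small $\eps$.

Next we introduce the effective diffusion matrix. Put
\begin{gather*}
\Gamma(y):=\int\nabla^\perp\Psi(x+y)\otimes\nabla^\perp\Psi(x)\,dx=(2\pi)^{-d}\int\zeta^\perp\otimes\zeta^\perp|\wh\Psi(\zeta)|^2\cos(\zeta\cdot y)\,d\zeta,\\
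\G(v,y):=2\Gamma(y)-\Gamma(y+v)-\Gamma(y-v).
\end{gather*}
With $\mathcal N$ a standard Gaussian vector in $\R^d$, let
\begin{equation}\label{Ddef}
\D(v):=\int_0^\infty\E\,\G(v,t^H\mathcal N)\,dt=\int\zeta^\perp\otimes\zeta^\perp\bigl(1-\cos(\zeta\cdot v)\bigr)\mathfrak m(\zeta)\,d\zeta.
\end{equation}
Here $\mathfrak m(\zeta)=2(2\pi)^{-d}|\wh\Psi(\zeta)|^2\int_0^\infty e^{-|\zeta|^2t^{2H}/2}dt$ is radial, nonnegative, bounded and compactly supported. Finally, set
$$D_k(v):=\ell_k^{2-\eps}\D(v/\ell_k),\qquad D:=\sum_{k\ge5}D_k,\qquad\mathcal L\Phi:=D:\nabla^2\Phi.$$
Since $|\D(v)|\le C\min(|v|^2,1)$, we have $|D(v)|\le C|v|^{2-\eps}$.

Only the first two components of $b$ are nonzero, so the difference of a $\lambda$-pair lies in the plane $\R^2\times\{0\}$. For $v\ne0$ in this plane, let $D_\parallel(v)\ge0$ and $D_\perp(v)\ge0$ be the values of the quadratic form $D(v)$ at $v/|v|$ and at $v^\perp/|v|$.

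\begin{lemma}\label{L:D}
If $\eps$ is small enough, there is $r_0\in(0,\frac14)$ such that $D_\perp(v)-D_\parallel(v)\ge|v|^{2-\eps}$ for $0<|v|\le r_0$.
\end{lemma}

\begin{proof}
By rotation invariance, $D_\perp-D_\parallel=\sum_k\ell_k^{2-\eps}Q(|v|/\ell_k)$, where
$$Q(r):=\int(\zeta_1^2-\zeta_2^2)(1-\cos r\zeta_1)\,\mathfrak m(\zeta)\,d\zeta.$$
Since $\mathfrak m$ is radial, $\int\zeta_1^4\mathfrak m=3\int\zeta_1^2\zeta_2^2\mathfrak m>0$. So $Q(r)\ge c_1r^2$ for $r\le r_1$, and $|Q|\le C_1$, where $c_1,r_1,C_1$ do not depend on $\eps$. The terms with $\ell_k<|v|/r_1$ contribute at least $-C_2|v|^{2-\eps}$. For small $|v|$, the remaining terms contribute at least
$$c_1|v|^2\sum_{k\ge5:\ \ell_k\ge|v|/r_1}\ell_k^{-\eps}\ge c_2\eps^{-1}|v|^{2-\eps}.$$
The constants $c_2,C_2$ do not depend on $\eps$ either, and the claim follows.
\end{proof}

\subsection{An approximate It\^o formula for the difference of two solutions}

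A \emph{test function of scale $\rho$} is a smooth function $\Phi$ supported in $\Ba(0,\rho)$ with $|\nabla^n\Phi|\le\rho^{-n}$ for $n\le3$. For such a function $\mathcal L\Phi$ is of order $\rho^{-\eps}$, so the error in the next statement is smaller than the main term by a power of $\rho$.

\begin{proposition}\label{P:ito}
Let $b$ be given by \eqref{drift} with $\eps$ small enough, and let $t_0\in(0,1)$. For every dyadic $\rho\le1$, every test function $\Phi$ of scale $\rho$ and every $\lambda$-pair with $\lambda\le\rho^{1-\eps}$,
$$\Bigl|\E\int_{t_0}^1\bigl(\chi(X_r)^2\mathcal L\Phi(v_r)+\lambda\partial_1\Phi(v_r)\bigr)\,dr\Bigr|\le C\rho^{-\eps+\eps^2/3}.$$
\end{proposition}

\begin{proof}
We may assume that $\rho$ is small. We take $\eta$ so small that $K\eta\le\eps^2/10$ for each of the constants $K$ below. The symbol $\cc$ denotes positive exponents that depend only on $H,d,\nu$, and not on $\eps$. In Steps 2--4 we discard, without further comment, the complements of events that hold $\rho$-w.o.p. This is legitimate because the quantities whose expectations we estimate are bounded by fixed powers of $\rho^{-1}$.

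Put $w_t:=w^{(\rho)}_t+\lambda t/\rho$, so that $\|w\|_m\le C_m\rho^{-\eps-K\eta}$. We claim that every function $\Theta$ supported in $\Ba(0,\rho)$ with $|\Theta|+\rho|\nabla\Theta|\le1$ satisfies
\begin{equation}\label{Theta}
|\Theta(v_t)-\Theta(v_s)|\le C\min(1,w_{s,t})^{1/q}\le Cw_{s,t}^{1/2}.
\end{equation}
We may assume that $w_{s,t}$ is small and $\min(|v_s|,|v_t|)\le\rho$. Then \eqref{young} gives first $|v_s|\le C\rho$, and next $|v_{s,t}|\le C\rho w_{s,t}^{1/q}$. This proves \eqref{Theta}. We shall also use that $\int_a^1w_{r-a,r}\,dr\le a\,w_{0,1}$ for any nondecreasing $w$.

By Corollary~\ref{C:diff} and the chain rule for Young integrals,
$$\Phi(v_1)-\Phi(v_{t_0})=\lambda\int_{t_0}^1\partial_1\Phi(v_r)\,dr+\sum_kJ_k,\qquad J_k:=\int_{t_0}^1\nabla\Phi(v_r)\cdot\bigl(b_k(Y_r)-b_k(X_r)\bigr)\,dr.$$
The left-hand side is bounded by $2$. So it suffices to compare $\sum_k\E J_k$ with $\sum_kJ_k'$, where
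$$J_k':=\E\int_{t_0}^1\chi(X_r)^2D_k(v_r):\nabla^2\Phi(v_r)\,dr.$$

\textbf{Step 1: scales far from $\rho$.} If $\ell_k>\rho^{1-\eps}$, write $J_k=\int\Theta(v):dR^k$ with $\Theta(v)=\nabla\Phi(v)\otimes v$. If $\ell_k<\rho^{1+\eps}$, write $J_k=(\ell_k/\rho)\int\Theta(v)\cdot dU^k$ with $\Theta=\rho\nabla\Phi$. Cut $[t_0,1]$ into $N_k\le1+w^k_{0,1}$ intervals on which $w^k$ increases by at most $1$. By Young's inequality on each interval, \eqref{Theta} and H\"older's inequality, either integral is at most
$$C\bigl(N_k+N_k^{1-1/q}w_{0,1}^{1/q}\bigr).$$
By \eqref{wk}, its expectation is at most $C\bigl(\ell_k^{-\eps}+(\ell_k\rho)^{-\eps/2}\bigr)\min(\ell_k,\rho)^{-K\eta}$. Summing, we get
$$\sum_{\ell_k>\rho^{1-\eps}}\E|J_k|\le C\rho^{-\eps+\eps^2/2-K\eta},\qquad\sum_{\ell_k<\rho^{1+\eps}}\E|J_k|\le C\rho^{-\eps^2-K\eta}.$$
Since $|J_k'|\le C\ell_k^{-\eps}\min(1,\ell_k^2/\rho^2)$, the sum of $|J_k'|$ over the same indices is at most $C\rho^{-\eps+\eps^2}$.

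There remain $O(\log\rho^{-1})$ indices $k$, those with $\rho^{1+\eps}\le\ell_k\le\rho^{1-\eps}$. We fix one of them and show that
\begin{equation}\label{goal}
|\E J_k-J_k'|\le C\rho^{\sqrt\eps/4}.
\end{equation}

\textbf{Step 2: expansion to second order.} Let $h:=\rho^{(1-2\eps)/H}$. Note that
\begin{equation}\label{scal}
h^H\ge\rho^{-\eps}\ell_k,\qquad h^{1/2}\rho^{\alpha}\le\rho^{1-K\eps},
\end{equation}
and that $|W_{s,t}|\le\rho^{1-3\eps}$ for $|t-s|\le h$. Call an index $j$ \emph{coarse} if $\ell_j>\rho^{1-\sqrt\eps}$, \emph{fine} if $\ell_j<\rho^{1+\sqrt\eps}$, and \emph{middle} otherwise. Let $b^c$ and $b^m$ be the sums of the coarse and of the middle blocks. Put
$$F(x,x'):=\nabla\Phi(x'-x)\cdot\bigl(b_k(x')-b_k(x)\bigr).$$
By \eqref{env}, $|\nabla^nF(x,x')|\le\rho^{-1-n-K\eps}b_k^*(x)$ for $n\le2$. For $r\in[t_0,1]$ let $s:=r-h$ and
$$\wh X_r:=X_s+W_{s,r}+hb^c(X_s),\qquad\wh Y_r:=Y_s+W_{s,r}+hb^c(Y_s)+h\lambda e_1.$$
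Both $\wh X_r-W_r$ and $\wh Y_r-W_r$ are $\F_s$-measurable. So \eqref{heat} and \eqref{scal} show that $\E F(\wh X_r,\wh Y_r)$ is smaller than any power of $\rho$. Further,
\begin{align*}
X_r-\wh X_r&=\int_s^rb^m(X_u)\,du+E^X_r,\\
E^X_r&:=\int_s^r\bigl(b^c(X_u)-b^c(X_s)\bigr)\,du+\sum_{j\text{ fine}}\int_s^rb_j(X_u)\,du,
\end{align*}
and similarly for $Y$.

We estimate $E^X$ in $L_2(t_0,1)$. By \eqref{env} and \eqref{occ2}, its first term has norm at most $h\rho^{1-K\eps}\sum_{j\text{ coarse}}\ell_j^{\alpha-1}$. Recall that $1-\alpha>\frac12$. The $j$th fine term is at most $\ell_j\bigl((w^j_{s,r})^{1/q}+w^j_{s,r}\bigr)$, so by \eqref{wk} its norm is at most $h^{1/2}\ell_j^{1-K\eps}$. Together with \eqref{scal} this gives
\begin{equation}\label{EX}
\|E^X\|_{L_2(t_0,1)}+\|E^Y\|_{L_2(t_0,1)}\le h^{1/2}\rho^{1+\sqrt\eps/2-K\eps}.
\end{equation}

By \eqref{holder} and \eqref{Skb}, the point $(\wh X_r,\wh Y_r)$ and all the points $(X_u+W_{u,r},Y_u+W_{u,r})$, $u\in[s,r]$, lie within $\rho^{1+\cc}$ of $(X_r,Y_r)$. Taylor's formula therefore yields
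$$F(X_r,Y_r)-F(\wh X_r,\wh Y_r)=\sum_{j\text{ middle}}\int_s^rF_j(X_u,v_u,W_{u,r})\,du+\mathrm{Err}_r,$$
where
\begin{align*}
F_j(x,v,y):={}&\nabla^2\Phi(v):\bigl(b_j(x+v)-b_j(x)\bigr)\otimes\bigl(b_k(x+v+y)-b_k(x+y)\bigr)\\
&+\nabla\Phi(v)\cdot\bigl((b_j(x+v)\cdot\nabla)b_k(x+v+y)-(b_j(x)\cdot\nabla)b_k(x+y)\bigr)
\end{align*}
and
$$|\mathrm{Err}_r|\le\rho^{-2-K\eps}b_k^*(X_r)\Bigl(|E^X_r|+|E^Y_r|+\rho^\cc\int_s^r\bigl(|b^m(X_u)|+|b^m(Y_u)|\bigr)\,du\Bigr).$$
By the Cauchy--Schwarz inequality, \eqref{occ2}, \eqref{scal} and \eqref{EX},
$$\int_{t_0}^1|\mathrm{Err}_r|\,dr\le\rho^{\sqrt\eps/2-K\eps}+\rho^{\cc-K\sqrt\eps}\le\rho^{\sqrt\eps/4}.$$
Write $\langle f\rangle:=\E\int_{t_0}^1\int_{r-h}^rf(X_u,v_u,W_{u,r})\,du\,dr$. We have shown that
\begin{equation}\label{second}
\E J_k=\sum_{j\text{ middle}}\langle F_j\rangle+O(\rho^{\sqrt\eps/4}).
\end{equation}

\textbf{Step 3: the oscillating part of $F_j$.} In this step $S_0$ and $\Delta_n$ act on the variable $x$. If $j\ne k$, the spectrum of $F_j$ lies in $\{|\zeta|\ge0.4/\ell_k\}$. The function $F_k$ is a finite sum of $L_k$-periodic functions of $x$, each multiplied by two translates of $\chi$ or of its derivatives. Hence $S_0F_k$ is obtained by replacing these periodic functions by their means, and the rest of $F_k$ has spectrum in $\{|\zeta|\ge2\pi/L_k-2\}$. In both cases $F_j-S_0F_j$ is a sum of $O(\log\rho^{-1})$ blocks $f:=\Delta_nF_j$ with $\ell_n\le\rho^{\varsigma/2}$. We claim that each of them satisfies
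\begin{equation}\label{osc}
|\langle f\rangle|\le\rho^{\cc-K\sqrt\eps}.
\end{equation}

For $|y|\le\rho^{1-3\eps}$, \eqref{env} gives $|F_j|+\rho|\nabla_vF_j|\le\rho^{-2-K\sqrt\eps}b_j^*(x)b_k^*(x)$. So for such $y$,
$$h\bigl(|f|+\rho|\nabla_vf|+\ell_n|\nabla_xf|\bigr)\le\bar F(x):=h\rho^{-2-K\sqrt\eps}\bigl((b_j^*b_k^*)*\phi_{\ell_n}\bigr)(x).$$
By \eqref{conv}, \eqref{env}, \eqref{scal} and \eqref{occ2},
\begin{equation}\label{Fbar}
\int_0^1\bar F(X_u)\,du\le\rho^{-K\sqrt\eps},\qquad\bar F\le\rho^{-K\sqrt\eps}\ell_n^{-\nu}.
\end{equation}

Let $a:=(\rho^{-\eps}\ell_n)^{1/H}$, $u':=u-a$ and $\psi:=X-W$. Condition on $\F_{u'}$ and $W_{u,r}$. By Lemma~\ref{L:gauss}(ii), $W_u$ remains Gaussian with standard deviation at least $c\rho^{-\eps}\ell_n$. So by \eqref{heat}, $\E f(W_u+\psi_{u'},v_{u'},W_{u,r})$ is smaller than any power of $\rho$.

By \eqref{holder}, $|\psi_{u',u}|\le\rho^\cc\ell_n$. Using also \eqref{conv} and \eqref{Theta}, we get
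$$h\bigl|f(X_u,v_u,W_{u,r})-f(W_u+\psi_{u'},v_{u'},W_{u,r})\bigr|\le C\bar F(X_u)\bigl(\rho^\cc+w_{u',u}^{1/2}\bigr).$$
For each $u$, the variable $r$ ranges over an interval of length at most $h$. It therefore remains to integrate the right-hand side in $u$. By \eqref{Fbar} and the Cauchy--Schwarz inequality, the result is at most
$$\rho^{\cc-K\sqrt\eps}+\rho^{-K\sqrt\eps}\bigl(\ell_n^{-\nu}a\,w_{0,1}\bigr)^{1/2}\le\rho^{\cc-K\sqrt\eps}+\rho^{-K\sqrt\eps}\ell_n^{(1/H-\nu)/2}.$$
Since $\nu<\frac1H$ and $\ell_n\le\rho^{\varsigma/2}$, this proves \eqref{osc}.

\textbf{Step 4: the mean of $F_k$.} It remains to compute $\langle S_0F_k\rangle$. Let $\mathsf u:=\nabla^\perp\Psi_k$. Because $(\ell_k/L_k)^d=\ell_k^\nu$, the mean over $x$ of $\mathsf u(x+y)\otimes\mathsf u(x)$ equals
$$\ell_k^{2\alpha}\sum_{z\in L_k\Z^d}\Gamma\bigl((y-z)/\ell_k\bigr).$$
For $|y|\le2\rho^{1-3\eps}$, the terms with $z\ne0$ add up to less than any power of $\rho$. The mean of $(\mathsf u(x)\cdot\nabla)\mathsf u(x+y)$ vanishes, since $\operatorname{div}\mathsf u=0$. Terms in which a derivative falls on $\chi$ gain a factor $\ell_k$, and replacing a translate of $\chi$ by $\chi(x)$ gains a factor $C\rho^{1-3\eps}$. Thus, for $|y|\le\rho^{1-3\eps}$,
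$$S_0F_k(x,v,y)=M(x,v,y)+O(\rho^{2\alpha-1-K\eps}),$$
where
$$M(x,v,y):=\ell_k^{2\alpha}\chi(x)^2\,\nabla^2\Phi(v):\G(v/\ell_k,y/\ell_k).$$
By \eqref{scal}, the remainder contributes $O(\rho^{1-K\eps})$ to $\langle S_0F_k\rangle$, and
$$h\bigl(|M|+|\nabla_xM|+\rho|\nabla_vM|+\rho|\nabla_yM|\bigr)\le\rho^{-K\eps}.$$

We now decouple $W_{u,r}$ from $(X_u,v_u)$. Let $u':=u-h^{1/2}$. By \eqref{holder} and \eqref{Theta}, replacing $(X_u,v_u)$ by $(X_{u'},v_{u'})$ in $\langle M\rangle$ costs at most $\rho^{-K\eps}(h^{H/2}+h^{1/4})$. Next, $W_{u,r}$ is the sum of $\E^{u'}W_{u,r}$ and a vector independent of $\F_{u'}$. By Lemma~\ref{L:gauss}(i),
$$\|\E^{u'}W_{u,r}\|_{L_2(\Omega)}\le Ch^{(1+H)/2}\le\rho^{1+\cc}.$$
We replace $\E^{u'}W_{u,r}$ by a copy independent of everything else, at the cost $\rho^{\cc-K\eps}$. This turns $W_{u,r}$ into $(r-u)^H\mathcal N$ with $\mathcal N$ independent of $(X,v)$. Then we restore $(X_u,v_u)$.

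Finally, put $t:=r-u$. Changing the range of $u$ to $[t_0,1]$ costs $O(h\rho^{-K\eps})$. We obtain
$$\langle M\rangle=\E\int_{t_0}^1\int_0^hM(X_u,v_u,t^H\mathcal N)\,dt\,du+O(\rho^{\cc-K\eps}).$$
Since $h^H\ge\rho^{-\eps}\ell_k$ and $\wh\Psi$ vanishes near the origin, the integral in $t$ may be extended to $(0,\infty)$, with $\E$ over $\mathcal N$ taken first, at a cost smaller than any power of $\rho$. By \eqref{Ddef} and $2\alpha+\frac1H=2-\eps$, the result is $J_k'$. Combined with \eqref{second} and \eqref{osc}, this gives \eqref{goal} for small $\eps$.
\end{proof}

\subsection{Non-existence of strong solutions}

\begin{proof}[Proof of Theorem~\ref{T:no}]
Let $b$ be given by \eqref{drift}, with $\eps$ so small that $b\in\B^\beta_p$ and that Lemma~\ref{L:D} and Proposition~\ref{P:ito} apply. Take any weak regularized solution in $\V$, and use it as both $X^1$ and $X^2$ in Lemma~\ref{L:shift}. Fix $t_0\in(0,1)$ and exponents
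$$\eps-\frac{\eps^2}3<\gamma<\gamma'<\eps.$$
For a small dyadic $\rho_*$ put $\lambda:=\rho_*^{1-\gamma'}$ and $v:=Y^\lambda-X$. Constants below do not depend on $\rho_*$.

Let $\Upsilon$ be a smooth function that equals $1$ on $\Ba(0,\frac14)$ and is supported in $\Ba(0,\frac12)$. Let $g$ be smooth and supported in $\Ba(0,2)$, with $g(v)=v\cdot e_1$ on $\Ba(0,1)$. For a small constant $\theta>0$ define the Lyapunov function
$$\Phi(v):=\Upsilon(v)\varphi(|v|)+\theta\rho_*^\gamma g(v/\rho_*),\qquad\varphi(r):=(\rho_*^2+r^2)^{\gamma/2}.$$
We have $|\nabla^n\Phi(v)|\le C_n(\rho_*+|v|)^{\gamma-n}$. A dyadic partition of unity therefore gives $\Phi=C\sum_{\rho_*\le\rho\le1}\rho^\gamma\Phi_\rho$, where each $\Phi_\rho$ is a test function of scale $\rho$. Since $\lambda\le\rho^{1-\eps}$ for $\rho\ge\rho_*$, Proposition~\ref{P:ito} yields
\begin{equation}\label{upper}
\E\int_{t_0}^1A_r\,dr\le C\sum_\rho\rho^{\gamma-\eps+\eps^2/3}\le C,\qquad A_r:=\chi(X_r)^2\mathcal L\Phi(v_r)+\lambda\partial_1\Phi(v_r).
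\end{equation}

Now we bound $A_r$ from below. As $\varphi''(r)\ge-\varphi'(r)/r$, Lemma~\ref{L:D} gives, for $|v|\le r_0$ in the plane,
$$\mathcal L[\varphi(|\cdot|)](v)=D_\parallel\varphi''(|v|)+D_\perp\frac{\varphi'(|v|)}{|v|}\ge\gamma|v|^{2-\eps}(\rho_*^2+|v|^2)^{\gamma/2-1}.$$
The second term of $\Phi$ contributes to $\mathcal L\Phi$ only for $\rho_*\le|v|\le2\rho_*$, and there by at most $C\theta\rho_*^{\gamma-\eps}$. We fix $\theta\in(0,1)$ so small that this is at most half of the right-hand side above. There are three cases.
\begin{itemize}
\item If $|v_r|\le\theta\rho_*/2$, then $\mathcal L\Phi\ge0$ and $\partial_1\Phi\ge\frac\theta2\rho_*^{\gamma-1}$. Hence $A_r\ge\frac\theta2\rho_*^{\gamma-\gamma'}$.
\item If $\theta\rho_*/2<|v_r|\le r_0$, then $A_r\ge\bigl(c\chi(X_r)^2-C\rho_*^{\eps-\gamma'}\bigr)|v_r|^{\gamma-\eps}$.
\item If $|v_r|>r_0$, then $A_r\ge-C$.
\end{itemize}
The function $\chi$ decays only polynomially, and $\sup_r|X_r|$ has all moments by \eqref{holder}. So $\rho_*$-w.o.p.\ $\inf_r\chi(X_r)^2\ge\rho_*^{(\eps-\gamma')/2}$. On this event, in all three cases,
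$$A_r\ge c\chi(X_r)^2(\rho_*+|v_r|)^{\gamma-\gamma'}-C.$$
Since always $|A_r|\le C\rho_*^{-1}$, we deduce from \eqref{upper} that for every $a\ge\rho_*$,
$$\E\int_{t_0}^1\chi(X_r)^2\bigl(a+|Y^\lambda_r-X_r|\bigr)^{\gamma-\gamma'}\,dr\le C.$$
Let $\rho_*\to0$ with $a$ fixed, using Lemma~\ref{L:shift}, and then let $a\to0$. This gives
$$\E\int_{t_0}^1\frac{\chi(X_r)^2}{|Y^0_r-X_r|^{\gamma'-\gamma}}\,dr<\infty.$$
Since $\chi>0$ and $t_0$ is arbitrary, for almost every $t$ we have $X_t\ne Y^0_t$ a.s. Given $W$, the variables $X_t$ and $Y^0_t$ are independent and have the same law. This law therefore has no atoms, and the solution is not strong. By Theorem~\ref{T:weak} a weak solution exists, so $(X,Y^0)$ is a pair of distinct solutions driven by the same noise.
\end{proof}

\appendix
\section{Gaussian bounds}

\begin{lemma}\label{L:gauss}
Let $0\le u'<u<r\le1$.
\begin{enumerate}
\item[\rm(i)] $\|\E^{u'}W_{u,r}\|_{L_2(\Omega)}\le C(r-u)(u-u')^{H-1}$.
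\item[\rm(ii)] Given $\F_{u'}$ and $W_{u,r}$, the vector $W_u$ is Gaussian with covariance $\sigma^2I$, where $\sigma\ge c(u-u')^H$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i). By \eqref{WB}, $\E^{u'}W_{u,r}$ is the conditional expectation given $W|_{[0,u']}$, so its norm depends only on the law of $W$. Realize $W$ by the Mandelbrot--Van Ness formula and condition on the whole past of the two-sided Brownian motion. This can only increase the norm, whose square is therefore at most
$$C\int_{-\infty}^{u'}\bigl((r-y)^{H-\frac12}-(u-y)^{H-\frac12}\bigr)^2dy\le C(r-u)^2(u-u')^{2H-2}.$$

(ii). The coordinates are independent, so let $d=1$. Then $\sigma$ is the infimum over $a\in\R$ of the standard deviation $\sigma_a$ of $V_{u',u}-a(V_{u',r}-V_{u',u})$. The part of this variable that is independent of $\F_u$ is $-aV_{u,r}$, so $\sigma_a\ge c|a|(r-u)^H$ by \eqref{lnd}. The triangle inequality gives $\sigma_a\ge c(u-u')^H-|a|(r-u)^H$. These two bounds imply the claim.
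\end{proof}

\begin{thebibliography}{99}\small

\bibitem{AGRT} L.~Anzeletti, L.~Galeati, A.~Richard, E.~Tanr\'e. On the density of singular SDEs with fractional noise and applications to McKean--Vlasov equations. arXiv:2506.11900.

\bibitem{ART} L.~Anzeletti, A.~Richard, E.~Tanr\'e. Regularisation by fractional noise for one-dimensional differential equations with distributional drift. \emph{Electron. J. Probab.} 28 (2023).

\bibitem{BCD} H.~Bahouri, J.-Y.~Chemin, R.~Danchin. \emph{Fourier Analysis and Nonlinear Partial Differential Equations}. Springer, 2011.

\bibitem{BC} R.~Bass, Z.-Q.~Chen. Stochastic differential equations for Dirichlet processes. \emph{Probab. Theory Related Fields} 121 (2001).

\bibitem{BV} T.~Buckmaster, V.~Vicol. Nonuniqueness of weak solutions to the Navier--Stokes equation. \emph{Ann. of Math.} 189 (2019).

\bibitem{BLMa} O.~Butkovsky, K.~L\^e, T.~Matsuda. Strong well-posedness and path-by-path uniqueness for fractional SDEs with integrable drifts. arXiv:2611.16344.

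\bibitem{BLM} O.~Butkovsky, K.~L\^e, L.~Mytnik. Stochastic equations with singular drift driven by fractional Brownian motion. arXiv:2302.11937.

\bibitem{BM} O.~Butkovsky, L.~Mytnik. Weak uniqueness for singular stochastic equations. arXiv:2405.13780.

\bibitem{CG} R.~Catellier, M.~Gubinelli. Averaging along irregular curves and regularisation of ODEs. \emph{Stochastic Process. Appl.} 126 (2016).

\bibitem{FIR} F.~Flandoli, E.~Issoglio, F.~Russo. Multidimensional stochastic differential equations with distributional drift. \emph{Trans. Amer. Math. Soc.} 369 (2017).

\bibitem{FV} P.~Friz, N.~Victoir. \emph{Multidimensional Stochastic Processes as Rough Paths}. Cambridge University Press, 2010.

\bibitem{GG} L.~Galeati, M.~Gerencs\'er. Solution theory of fractional SDEs in complete subcritical regimes. \emph{Forum Math. Sigma} 13 (2025).

\bibitem{Ger} M.~Gerencs\'er. Regularisation by regular noise. \emph{Stoch. Partial Differ. Equ. Anal. Comput.} 11 (2023).

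\bibitem{HL} M.~Hairer, X.-M.~Li. Generating diffusions with fractional Brownian motion. \emph{Comm. Math. Phys.} 396 (2022).

\bibitem{HR} E.~Hess-Childs, K.~Rowan. Sharp pathwise nonuniqueness for additive SDEs. arXiv:2604.23883.

\bibitem{KS} I.~Karatzas, S.~Shreve. \emph{Brownian Motion and Stochastic Calculus}, 2nd ed. Springer, 1991.

\bibitem{KY} H.~Kozono, M.~Yamazaki. Semilinear heat equations and the Navier--Stokes equation with distributions in new function spaces as initial data. \emph{Comm. Partial Differential Equations} 19 (1994).

\bibitem{KR} N.~Krylov, M.~R\"ockner. Strong solutions of stochastic equations with singular time dependent drift. \emph{Probab. Theory Related Fields} 131 (2005).

\bibitem{Le} K.~L\^e. A stochastic sewing lemma and applications. \emph{Electron. J. Probab.} 25 (2020).

\bibitem{LJR} Y.~Le Jan, O.~Raimond. Integration of Brownian vector fields. \emph{Ann. Probab.} 30 (2002).

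\bibitem{NO} D.~Nualart, Y.~Ouknine. Regularization of differential equations by fractional noise. \emph{Stochastic Process. Appl.} 102 (2002).

\bibitem{SM} E.~S\"onmez, Y.~Mishura. Strong uniqueness for fractional stochastic differential equations with sign drift. arXiv:2610.30889.

\bibitem{Ver} A.~Veretennikov. Strong solutions and explicit formulas for solutions of stochastic integral equations. \emph{Mat. Sb.} 111 (1980).

\bibitem{WA} \emph{Weak approximation rates for SDEs driven by fractional Brownian motion with bounded drift}. Preprint, arXiv:2612.16249.

\bibitem{ZZ} X.~Zhang, G.~Zhao. Heat kernel and ergodicity of SDEs with distributional drifts. arXiv:1710.10537.

\bibitem{Zv} A.~Zvonkin. A transformation of the phase space of a diffusion process that will remove the drift. \emph{Mat. Sb.} 93 (1974).

\end{thebibliography}

\end{document}
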